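\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\tsp}{tsp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\err}{err}

\title{Universal Tours in Euclidean Spaces of Any Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{universal tour} is a linear order on a metric space, fixed in advance, that is used to visit whichever subset is later requested. The space-filling curve heuristic [Platzman and Bartholdi, JACM'89] is within a factor $O(\log n)$ of optimal on $n$ points. For the planar grid this was improved to $O(\log n/\log\log n)$ [Christodoulou and Sgouritsa, SODA'17]. In three or more dimensions the logarithmic bound has remained the best available.

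We construct, for every fixed $d$ and every $n$, an order on $[0,1]^d$ whose ratio on all sets of at most $n$ points is $(\log n)^{2/3}(\log\log n)^{O(d)}$. Thus the exponent drops to $2/3$ regardless of the dimension. We also settle the randomized problem: for every fixed $d\ge2$, the best expected ratio of a random order is $\Theta(\sqrt{\log n})$. The lower bound holds already on the $n\times n$ grid, where the previous bound, even for deterministic orders, was $\Omega((\log n/\log\log n)^{1/6})$. Both upper bounds adapt the directional strip partitions that underlie the optimal Euclidean tree covers of Chang et al.
\end{abstract}

\section{Introduction}

Let $\prec$ be a linear order on a set $X\subseteq\R^d$. For a finite $S\subseteq X$, write $\cost_\prec(S)$ for the length of the path that visits $S$ in this order, and $\tsp(S)$ for the length of a shortest closed tour of $S$. The \emph{ratio} of $\prec$ on $S$ is $\cost_\prec(S)/\tsp(S)$; closing the path changes it by at most $1/2$. The \emph{universal traveling salesman problem} asks for one order with small ratio on every $S$. In the \emph{randomized} problem the order is drawn from a distribution, $S$ is chosen without seeing the outcome, and the expected ratio is measured. Throughout, $d\ge 2$ is a constant, and asymptotic notation hides factors that depend only on $d$.

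Platzman and Bartholdi~\cite{PB89} ordered the unit square along a space-filling curve and proved a ratio of $O(\log n)$ on $n$-point sets. The logarithm has a simple source: there are $O(\log n)$ relevant distance scales, and the order may waste $\Theta(\tsp(S))$ at each. Bertsimas and Grigni~\cite{BG89} showed that this waste does occur, even for collinear points, and conjectured that no order avoids it.

Their conjecture for the $n\times n$ grid was refuted by Christodoulou and Sgouritsa~\cite{CS17}, who achieved $O(\log n/\log\log n)$. The lower bound for the grid is $\Omega((\log n/\log\log n)^{1/6})$, due to Hajiaghayi, Kleinberg, and Leighton~\cite{HKL06}. Kravaris~\cite{Kra24} recently pointed out that this gap persists. For $d\ge3$ we know of no published bound below $O(\log n)$, with or without randomization.

\subsection{Short Survey on Universal Tours}

\paragraph{General metrics.}
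Jia et al.~\cite{JLNRS05} gave polylogarithmic ratios for arbitrary $n$-point metrics. Random tree embeddings give expected ratio $O(\log n)$~\cite{SS08}, and there are logarithmic lower bounds on expanders~\cite{GKSS10,BCK11}.

\paragraph{Doubling metrics.}
Ratio $O(\log n)$ is attainable in doubling metrics~\cite{JLNRS05}, and more generally in spaces of finite Assouad--Nagata dimension~\cite{EM23}.

\paragraph{Euclidean metrics.}
Two versions of the problem appear in the literature. In the first, the order may depend on $n$, as it does whenever the ground set is finite; this is the setting of~\cite{JLNRS05,CS17} and of the present paper. In the second, a single order of the square has to serve all $n$. For that version Kravaris~\cite{Kra24} proved a lower bound of $\Omega(\sqrt{\log n/\log\log n})$, with a constant depending on the order.

\subsection{Main Results}

Our main result lowers the exponent of the logarithm to $2/3$ in all fixed dimensions.

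\begin{theorem}\label{thm:det}
For every $n\ge 16$ there is a linear order $\prec$ on $[0,1]^d$ such that every set $S$ of at most $n$ points satisfies
\[
\cost_\prec(S)=O\big((\log n)^{2/3}(\log\log n)^{3d+5}\big)\cdot\tsp(S).
\]
\end{theorem}

After scaling, the theorem applies to every $n$-point ground set in $\R^d$, and in particular to grids. With randomization we can do better, and here we determine the answer up to a constant factor.

\begin{theorem}\label{thm:rand}
For every $n\ge2$ there is a random linear order $\prec$ on $[0,1]^d$ such that every set $S$ of at most $n$ points satisfies $\E[\cost_\prec(S)]=O(\sqrt{\log n})\cdot\tsp(S)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $n\ge 2$ and every random linear order $\prec$ on the $n\times n$ grid, there is a set $S$ of between $2$ and $n$ grid points with $\E[\cost_\prec(S)]=\Omega(\sqrt{\log n})\cdot\tsp(S)$.
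\end{theorem}

Theorem~\ref{thm:lower} includes deterministic orders, so it strengthens the lower bounds of~\cite{HKL06,Kra24}. We do not close the deterministic problem: in each dimension its exponent is now confined to $[1/2,2/3]$.

\subsection{Technical Highlights}

\subsubsection{From strips to orders}

Our starting point is the tree cover of Chang, Conroy, Le, Milenkovi\'c, Solomon, and Than~\cite{CCL24}. They cut each quadtree cell into thin parallel strips. Pairs that are aligned with a strip are served by sorting along its direction and routing through an extreme point. Because the strips of one direction are disjoint, they share a constant number of trees, so the construction pays for directions and not for locations. Gao and Har-Peled~\cite{GH24} use directions to a similar effect for locality-sensitive orderings.

We keep the thin parallel pieces and the extreme points, but we have only one order to spend. We therefore make the pieces thin \emph{along} the sorting direction $v$: our cells have thickness $h$ and diameter about $Mh$, and they are swept in direction $v$. The sweep then suits every direction except those within about $1/M$ of $v^\perp$. A scale at which the optimal tour is nearly straight, and has a suitable direction, costs almost nothing. The scales at which it is not straight are paid for, all together, by Jones's traveling salesman theorem~\cite{Jon90,Oki92}. For a random $v$ the ratio is $O(M+\log n/M)$, which gives Theorem~\ref{thm:rand}.

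\subsubsection{Removing the randomness}

An adversary who knows $v$ will place the points in $v^\perp$. So we let $v$ depend on the level, turning it by $1/M$ from each level to the next. Two difficulties arise.

\paragraph{Step 1: Stop the tour from tracking the bad directions.}
When $d\ge3$, every rotation has directions that stay orthogonal to $v$, and nearby directions leave $v^\perp$ only slowly. We move $v$ along $M$ great circles in random position, and show that no curve gains much by tracking it. The certificate is a sequence of \emph{norms}, one per level, which grows in the currently bad directions. The triangle inequality alone then makes the length of the tour, measured at level $k$ in the $k$th norm, a potential function. This is in the spirit of Bellman-function proofs of square function estimates. Convexity of the norms costs a factor of about $M^2$ in every dimension, and the ratio becomes roughly $M^2+\log n/M$.

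\paragraph{Step 2: Control the overlay of levels.}
Cells of different levels are no longer nested, and hyperplanes from many coarse levels may pass through one small region. We snap coarse boundaries to dyadic grids, so that only $O(\log M)$ levels matter locally. We then represent each cell by its two extreme points and bound the growth of the resulting path one level at a time.

\subsection{Organization}

Section~\ref{sec:slab} defines our orders. Section~\ref{sec:rand} proves Theorems~\ref{thm:rand} and~\ref{thm:lower}, and Section~\ref{sec:det} proves Theorem~\ref{thm:det}.

\section{Slab Orders}\label{sec:slab}

\subsection{Construction}

Let $M$ be an integer exceeding a sufficiently large constant that depends on $d$. Put $\delta=1/M$ and $h_j=2^{-j}$. Let $e_1,\dots,e_d$ be the standard basis and let $e_0=0$.

\begin{definition}
Let $(v_j)$ be unit vectors with $|v_{j+1}-v_j|\le\delta$, and let $\pi_j$ be maps with $|\pi_j(x)-x|\le\sqrt d\,\delta^3h_j$. Put $u_{j,i}=v_j+\delta e_i$ for $0\le i\le d$. The \emph{level-$j$ label} of $x\in[0,1]^d$ is the vector
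\[
\big(\lfloor 2^j\ip{\pi_j(x),u_{j,0}}\rfloor,\ \dots,\ \lfloor 2^j\ip{\pi_j(x),u_{j,d}}\rfloor\big).
\]
The \emph{slab order} compares points lexicographically by the concatenation of their labels at levels $0,1,2,\dots$. A \emph{level-$j$ cell} is a class of points whose labels agree at all levels up to $j$.
\end{definition}

Each cell is an interval of the order. Call $Y$ a \emph{level-$j$ pancake} if all $x,y\in Y$ satisfy
\[
|\ip{x-y,v_j}|\le2h_j\quad\text{and}\quad|x-y|\le 8dMh_j .
\]

\begin{observation}\label{obs:pancake}
\leavevmode
\begin{enumerate}
\item Every level-$j$ cell is a level-$j$ pancake. In particular, the slab order is a linear order.
\item On a level-$j$ pancake, each coordinate of each label at a level $k\le j+1$ ranges over $O(1)$ consecutive integers. In particular, a level-$j$ cell contains $O(1)$ level-$(j+1)$ cells.
\item A set of diameter $O(Mh_j)$ whose extent in direction $v_j$ is at most $ah_j$ is a union of $O(1+a)$ level-$j$ pancakes.
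\end{enumerate}
\end{observation}

\begin{proof}
Points $x,y$ of one cell have $|\ip{x-y,u_{j,i}}|\le h_j+4\sqrt d\,\delta^3h_j\le2h_j$ for all $i$. The case $i=0$ is the first pancake condition. Subtracting it from the other cases bounds each coordinate of $x-y$ by $4Mh_j$, which gives the second.

Next, $|u_{k,i}-v_j|\le(|j-k|+1)\delta$. So a level-$j$ pancake has extent $O((|j-k|+1)h_j)=O(h_k)$ along $u_{k,i}$, and applying $\pi_k$ adds only $O(h_k)$.

For the last item, cut the set into $O(1)$ parts of diameter at most $8dMh_j$, and slice each part orthogonally to $v_j$.
\end{proof}

\subsection{Flatness of the Optimal Tour}

In both upper bounds we fix $S$ with $2\le|S|\le n$, let $\Gamma$ be a shortest closed tour of $S$, and let $W=\tsp(S)$. Dyadic cubes are half-open. For a dyadic cube $Q$ of side $r=r(Q)$, let $3Q$ be the closed concentric cube of side $3r$. The number of dyadic cubes of side $r$ that meet $\Gamma$ is $O(1+W/r)$.

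For such a cube, let $\beta(Q)$ be the least $\beta$ such that $\Gamma\cap3Q$ lies within distance $\beta r$ of some line. Let $e(Q)$ be a unit vector along that line. Then $\beta(Q)=O(1)$, and all $x,y\in\Gamma\cap 3Q$ satisfy
\begin{equation}\label{eq:flat}
x-y=t\,e(Q)+z\quad\text{with } z\perp e(Q)\text{ and } |z|\le2\beta(Q)r .
\end{equation}

We use two published results. The first is due to Jones in the plane and to Okikiolu in higher dimensions.

\begin{lemma}[\cite{Jon90,Oki92}]\label{lem:jones}
For a curve $\Gamma\subset\R^d$ of length $W$, we have $\sum_Q\beta(Q)^2r(Q)=O(W)$, where the sum is over all dyadic cubes meeting $\Gamma$.
\end{lemma}

\begin{lemma}[\cite{DNS95,NS07}]\label{lem:spanner}
Every finite $S\subset\R^d$ has a straight-line graph $G$ on vertex set $S$, of total length $O(\tsp(S))$, in which all $p,q\in S$ are joined by a path of length at most $2|p-q|$.
\end{lemma}

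\section{Optimal Randomized Orders}\label{sec:rand}

\subsection{The Upper Bound}

Draw a unit vector $v$ uniformly at random. Use the slab order in which $v_j=v$ and $\pi_j$ is the identity for all $j$. This is a variant of the Z-order in squashed coordinates, and it has two convenient properties.

First, the level-$j$ label determines all earlier labels. By Observation~\ref{obs:pancake}, a level-$j$ pancake therefore meets $O(1)$ level-$j$ cells. Second,
\begin{equation}\label{eq:mono}
x\ne y\ \text{ and }\ \ip{y-x,v}\ge\delta|y-x|\quad\Longrightarrow\quad x\prec y,
\end{equation}
because no label coordinate decreases from $x$ to $y$.

A \emph{jump} is a pair $p\prec q$ of consecutive points of $S$. For a dyadic cube $Q$ of side $r$, let $J(Q)$ count the jumps with $p\in Q$ and $r/4<|p-q|\le r/2$. Only cubes that meet $S$ and have $r<\min\{2W,4\sqrt d\}$ are relevant. Write $\beta=\beta(Q)$ and $\alpha=|\ip{e(Q),v}|$.

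\begin{claim}\label{clm:jumps}
$J(Q)=O(1+M(\alpha+\beta))$. In particular, $J(Q)=O(M)$.
\end{claim}

\begin{proof}
Let $j$ be the first level with $8dMh_j\le r/4$; then $h_j=\Theta(\delta r)$. A counted jump leaves its level-$j$ cell, so $p$ is the last point of $S$ in that cell. By~\eqref{eq:flat}, the extent of $S\cap Q$ along $v$ is $O((\alpha+\beta)r)$. Hence $S\cap Q$ is covered by $O(1+M(\alpha+\beta))$ pancakes, each of which meets $O(1)$ cells.
\end{proof}

Take $G$ from Lemma~\ref{lem:spanner}. Call $Q$ \emph{gapped} if $3Q$ contains an edge of $G$ with length in $(r/16,r]$. An edge is responsible for $O(1)$ gapped cubes, so their sides sum to $O(W)$.

\begin{claim}\label{clm:nojump}
If $Q$ is not gapped and $\alpha\ge40(\beta+\delta)$, then $J(Q)=0$.
\end{claim}

\begin{proof}
Suppose that $(p,q)$ is counted. As $\beta\le1/40$, we can orient $e=e(Q)$ so that $\ip{q-p,e}\ge r/5$. The graph $G$ has a path from $p$ to $q$ of length at most $r$. This path stays in $3Q$, so its edges have length at most $r/16$. Hence one of its vertices $m$ satisfies $\ip{m-p,e}\ge r/16$ and $\ip{q-m,e}\ge r/16$.

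Let $\sigma$ be the sign of $\ip{e,v}$. By~\eqref{eq:flat},
\[
\sigma\ip{m-p,v}\ge\alpha r/16-2\beta r\ge\delta r\ge\delta|m-p|,
\]
and the same holds for $q-m$. By~\eqref{eq:mono}, the point $m\in S$ lies strictly between $p$ and $q$ in the order, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
For a uniform $v$ we have $\Pr[\alpha\le t]=O(t)$. By the two claims, a cube that is not gapped has
\[
\E[J(Q)]=O\big((\beta+\delta)(1+M(\beta+\delta))\big)=O(\delta+M\beta^2).
\]
The jumps of length at most $W/n$ have total length at most $W$. The other jumps involve $O(\log n)$ values of $r$, each with $O(W/r)$ cubes. Gapped cubes contribute $O(MW)$ in total. By Lemma~\ref{lem:jones}, the remaining cubes contribute $O(\delta W\log n+MW)$ in expectation. Choose $M=\Theta(\sqrt{\log n})$.
\end{proof}

\subsection{The Lower Bound}

As in~\cite{BG89,HKL06,Kra24}, we force the order to backtrack at many scales and charge the backtracks to its jumps. Those works place the points near a straight line. We use a Koch-type curve, the standard example showing that the square in Lemma~\ref{lem:jones} is sharp. Its advantage is that backtracks then follow from symmetry alone.

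\paragraph{The curve.}
Let $\theta=2\pi/M$, $\rho=1/(3+2\cos\theta)$, $L=M^2$, and $s_i=\rho^i$. Start with a directed unit segment at the origin. In each of $L$ rounds, replace every edge by five \emph{children}. Each child is $\rho$ times as long as the edge, and they make angles $0,\theta,0,-\theta,0$ with it.

Level $i$ has $5^i$ edges of length $s_i$. Since $1\le5\rho\le1+O(\theta^2)$, the final path has length $O(1)$. The first and last children are parallel to their parent, so consecutive edges of any level turn by at most $\theta$.

Let $V$ be the set of initial vertices of the level-$L$ edges. For an edge $E$ of level $i$, let $V(E)\subseteq V$ consist of those that come from descendants of $E$. These sets partition $V$, and each is the same pattern placed on its edge by a rotation and a translation. Summing a geometric series shows that all descendants of $E$ lie within $\theta s_i$ of $E$.

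\begin{claim}\label{clm:sep}
If $E,E'$ are distinct non-adjacent edges of level $i$, then $V(E)$ and $V(E')$ are at distance at least $s_i/2$.
\end{claim}

\begin{proof}
If their parents are distinct and non-adjacent, use induction. Otherwise $E$, $E'$, and the edges between them all make angle at most $2\theta$ with the first parent. Projecting onto that parent's direction shows that the distance is at least $s_i\cos2\theta-2\theta s_i\ge s_i/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $n$ is large. Take the largest $M$ with $201\cdot5^{M^2}\le n$, so that $M=\Theta(\sqrt{\log n})$. Scale the grid to fill $[-5,5]^2$; its spacing is then at most $s_L/20$.

Let $g(x)=Ax+z$, where $A$ is a uniform rotation and $z$ is uniform in the disc of radius $3$ about the origin. Let $\bar g(x)$ be the grid point nearest to $g(x)$, and put $S=\bar g(V)$. By Claim~\ref{clm:sep}, $\bar g$ is injective on $V$. Also $|S|=5^L\le n$ and $\tsp(S)=O(1)$. By averaging, it suffices to show that $\E_g[\cost_\prec(S)]=\Omega(M)$ for each fixed order.

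Consider a level $i\ge\log_2M$, so that $Ms_i\le1$. Let $E^-,E,E^+$ be the second, third, and fourth children of an edge of level $i-1$. Call $E$ \emph{good} if the earliest point of $\bar g(V(E^-)\cup V(E)\cup V(E^+))$ belongs to $\bar g(V(E))$.

These three edges are consecutive sides of a regular $M$-gon, whose center $c$ has $|c|\le2$. Let $R$ be the rotation about $c$ that takes each side to the next. Then $R^{\pm1}V(E)=V(E^\pm)$. The event $|g(c)|\le1$ has probability $1/9$, and conditioned on it, $g$ and $g\circ R$ have the same distribution. The earliest point of $\bigcup_m\bar g(R^mV(E))$ lies in one of these $M$ sets, so $E$ is good for at least one of the $M$ maps $g\circ R^m$. It follows that
\[
\Pr[E\text{ is good}]\ge\frac1{9M}.
\]

Charge $s_i$ to the earliest point $p$ of $\bar g(V(E))$ for each good $E$ of level $i$. By Claim~\ref{clm:sep}, every point of $S$ that precedes $p$ is at distance at least $s_i/4$ from $p$. A point is charged at most once per level, and $\rho\le1/2$. So its total charge is at most $8$ times the length of the jump into it, except that the first point of $S$ is charged at most $2$. Therefore
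\[
8\,\E_g[\cost_\prec(S)]+2\ \ge\sum_{\log_2M\le i\le L}\frac{5^{i-1}s_i}{9M}\ \ge\ \frac{L-\log_2M}{45M}=\Omega(M).\qedhere
\]
\end{proof}

\section{Deterministic Orders}\label{sec:det}

This section proves Theorem~\ref{thm:det}. Put
\[
\tau=\lceil3\log_2M\rceil\qquad\text{and}\qquad\psi(a)=\frac1{1+M^2a^2}.
\]
For a unit vector $x$, the quantity $\psi(\ip{x,v_j})$ measures how bad direction $x$ is at level $j$. We will repeatedly use that, for $b\ge 0$,
\begin{equation}\label{eq:psi}
|a'|\le|a|+b\quad\Longrightarrow\quad\psi(a)\le(1+2M^2b^2)\cdot 2\psi(a').
\end{equation}

\subsection{Choosing the Directions}

Write $x_\Pi$ for the orthogonal projection of $x$ onto a plane $\Pi$ through the origin.

\begin{lemma}\label{lem:legs}
There is a closed curve on the unit sphere consisting of $M$ \emph{legs}, where leg $m$ is a great-circle arc of length in $[\pi,2\pi]$ in a two-dimensional plane $\Pi_m$, such that for all unit vectors $x$ and integers $i\ge0$,
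\[
\#\{m:\ |x_{\Pi_m}|^2\le2^i\delta\}=O(2^i\tau).
\]
\end{lemma}

\begin{proof}
Draw $z_1,\dots,z_M$ independently and uniformly from the sphere. Let leg $m$ be the longer great-circle arc from $z_m$ to $z_{m+1}$, with indices taken cyclically. Each $\Pi_m$ is a uniformly random plane, so $\Pr[|x_{\Pi_m}|^2\le t]=O(t)$. The planes fall into three classes, each of which is mutually independent.

Fix $x$ and $i$. The number of $m$ with $|x_{\Pi_m}|^2\le4\cdot2^i\delta$ has mean $O(2^i)$. By a Chernoff bound in each class, it is $O(2^i\tau)$ except with probability $M^{-2d}$. Take a union bound over $i\le\log_2M$ and over a $\sqrt\delta$-net of the sphere of size $O(M^{d/2})$. Replacing $x$ by the nearest net point changes $|x_{\Pi_m}|$ by at most $\sqrt\delta$, so the bound extends to all $x$. For $i>\log_2M$ it is trivial.
\end{proof}

Fix such a curve and parametrize it periodically at unit speed as $v(t)$, with leg $1$ starting at $t=0$. Its period is $T\ge\pi M$. Define
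\[
v_k=v(k\delta)\qquad\text{for all integers }k.
\]
Call $k$ a \emph{reset} if $(k\delta,(k+1)\delta]$ contains a multiple of $T$. The next lemma is the core of the construction.

\begin{lemma}\label{lem:norms}
There are $\lambda=O(M^2\tau)$ and norms $F_k$ on $\R^d$, one for each integer $k$, such that every unit vector $x$ satisfies $\lambda\le F_k(x)\le2\lambda$ and
\[
F_{k+1}(x)-F_k(x)\ \ge\ \tfrac16\psi(\ip{x,v_k})-
\begin{cases}O(M\tau^2)&\text{if $k$ is a reset,}\\0&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
For $y$ in a plane and a unit vector $w$ in that plane, let
\[
b(y,w)=\frac1{1+M^2|y|^2\ip{y,w}^2}.
\]
Integrating $M\,b(y,w)$ over the whole unit circle of vectors $w$ gives
\[
R(y)=\frac{2\pi M}{\sqrt{1+M^2|y|^4}}.
\]
Suppose that $t\in[0,T)$ lies in leg $m$, which starts at time $t_m$. Define
\[
g_t(x)=\sum_{m'<m}R(x_{\Pi_{m'}})+M\int_{t_m}^tb(x_{\Pi_m},v(s))\,ds .
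\]
Thus each finished leg is counted as a full circle. The function $g_t$ is smooth, even, and nonnegative.

\medskip\noindent\emph{Growth.}
Let $x$ be a unit vector and let $s$ lie in leg $m$. Then $|x_{\Pi_m}|\le1$ and $\ip{x_{\Pi_m},v(s)}=\ip{x,v(s)}$, so $b(x_{\Pi_m},v(s))\ge\psi(\ip{x,v(s)})$. Passing to the next leg can only increase $g_t(x)$. Hence, for $0\le t\le t'<T$,
\begin{equation}\label{eq:growth}
g_{t'}(x)-g_t(x)\ge M\int_t^{t'}\psi(\ip{x,v(s)})\,ds .
\end{equation}

\medskip\noindent\emph{Derivatives of the finished legs.}
We have $R(y)=MR_0(\sqrt M\,y)$ for $R_0(y)=2\pi(1+|y|^4)^{-1/2}$. Consequently, for $\ell=0,1,2$,
\[
|\nabla^\ell R(y)|=O\big(M^{1+\ell/2}(1+M|y|^2)^{-1-\ell/2}\big).
\]
Fix a unit vector $x$, group the legs by the dyadic size of $1+M|x_{\Pi_m}|^2$, and apply Lemma~\ref{lem:legs}. There are $O(\tau)$ groups. The sum over all legs is $O(M\tau^2)$ for $\ell=0$, and $O(M^2\tau)$ for $\ell=1,2$.

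\medskip\noindent\emph{Derivatives of the current leg.}
Denote the integral term by $I(y)$, where $y=x_{\Pi_m}$ and $|y|\le1$. Clearly $I=O(M)$. We show that its first and second derivatives are $O(M^2)$.

If $|y|^2\le\delta$, the polynomial $q=M^2|y|^2\ip{y,w}^2$ has $|\nabla q|=O(\sqrt M)$ and $|\nabla^2q|=O(M)$. So the first two derivatives of $b=1/(1+q)$ are $O(M)$, as required.

Otherwise write $y$ in polar coordinates $(\varrho,\varphi)$, with angles measured from $v(t_m)$ in the direction of the leg. Put $A=M\varrho^2\ge1$. Then
\[
I=M\int_{-\varphi}^{t-t_m-\varphi}f(A,s)\,ds,\qquad f(A,s)=\frac1{1+A^2\cos^2s}.
\]
Here $0\le f\le1$, $A\partial_Af=-2f(1-f)$, and $|\partial_sf|\le A$. Derivatives in $\varphi$ produce only endpoint terms, and $\varrho\partial_\varrho=2A\partial_A$. It follows that $\partial_\varphi I$, $\varrho\partial_\varrho I$, $(\varrho\partial_\varrho)^2I$, and $\varrho\partial_\varrho\partial_\varphi I$ are all $O(M)$, while $\partial_\varphi^2I=O(MA)$. In Cartesian coordinates this gives
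\[
|\nabla I|=O(M/\varrho)=O(M^{3/2})\quad\text{and}\quad|\nabla^2I|=O(MA/\varrho^2)=O(M^2).
\]

\medskip\noindent\emph{The norms.}
We have shown that at every unit vector, $g_t=O(M\tau^2)$ and $|\nabla g_t|+|\nabla^2g_t|=O(M^2\tau)$. For $t=k\delta\bmod T$, put
\[
F_k(x)=\lambda|x|+|x|\,g_t(x/|x|),\qquad F_k(0)=0 .
\]
Both summands are positively homogeneous of degree one, so at a unit vector $x$ their Hessians annihilate $x$. On $x^\perp$, the first Hessian is $\lambda$ times the identity, and the second has norm $O(M^2\tau)$.

Choose $\lambda$ to be a sufficiently large constant times $M^2\tau$. Then $F_k$ is convex on each line that avoids the origin, and by continuity on every line. It is even and lies between $\lambda|x|$ and $2\lambda|x|$, so it is a norm.

If $k$ is not a reset, the claimed increment follows from~\eqref{eq:growth} and~\eqref{eq:psi}, since $v(s)$ stays within $\delta$ of $v_k$ on an interval of length $\delta$. If $k$ is a reset, it follows from $0\le g_t=O(M\tau^2)$ and $\psi\le1$.
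\end{proof}

We can now bound how often the tour points in a bad direction. Let $\mathcal Q_k$ be the set of dyadic cubes of side $2^{-k}$ that meet $\Gamma$.

\begin{lemma}\label{lem:bad}
Let $K$ be a finite interval of integers with $2^{-k}\le2\diam\Gamma$ for all $k\in K$. Then
\[
\sum_{k\in K}\sum_{Q\in\mathcal Q_k}r(Q)\,\psi(\ip{e(Q),v_k})=O\big(\tau^2(M^2+\delta|K|)\big)\cdot W .
\]
\end{lemma}

\begin{proof}
An arc of diameter at least $s$ can be cut into subarcs with diameters in $[s,2s]$: cut whenever the diameter reaches $s$, and merge the remainder into the last piece. Applying this repeatedly gives nested partitions $\mathcal A_k$ of $\Gamma$, for $k\ge\min K$, into arcs with diameters in $[2^{-k}/4,\,2^{-k}/2]$.

For $A\in\mathcal A_k$, let $x_A$ maximize $F_k$ among differences of two points of $A$, and let $\hat x_A=x_A/|x_A|$. Then $|x_A|\ge\diam(A)/2\ge2^{-k}/8$, and $\sum_{A\in\mathcal A_k}|x_A|\le W$. Define
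\[
\Psi_k=\sum_{A\in\mathcal A_k}F_k(x_A)\ \le\ 2\lambda W .
\]
The vector $x_A$ is a sum of differences, at most one from each subarc of $A$ in $\mathcal A_{k+1}$. So the triangle inequality for $F_{k+1}$ gives $\Psi_{k+1}\ge\sum_{A\in\mathcal A_k}F_{k+1}(x_A)$.

Apply Lemma~\ref{lem:norms} to each $x_A$ and sum over $k\in K$. There are at most $1+\delta^2|K|$ resets in $K$, so
\begin{equation}\label{eq:chords}
\sum_{k\in K}\sum_{A\in\mathcal A_k}|x_A|\,\psi(\ip{\hat x_A,v_k})=O\big(\lambda+M\tau^2(1+\delta^2|K|)\big)\cdot W .
\end{equation}

Finally, assign to each $Q\in\mathcal Q_k$ an arc $A\in\mathcal A_k$ that meets it. Then $A\subset3Q$, and each arc is assigned $O(1)$ times. By~\eqref{eq:flat}, $|\ip{\hat x_A,v_k}|\le|\ip{e(Q),v_k}|+16\beta(Q)$. Hence~\eqref{eq:psi} gives
\[
\psi(\ip{e(Q),v_k})=O\big(\psi(\ip{\hat x_A,v_k})+M^2\beta(Q)^2\big).
\]
Multiply by $r(Q)\le8|x_A|$, sum, and use~\eqref{eq:chords} and Lemma~\ref{lem:jones}.
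\end{proof}

\subsection{Bounding the Number of Cells}

Group the levels into blocks, with level $j$ in block $b=\lfloor j/\tau\rfloor$. Let $\pi_j(x)$ be the lower corner of the dyadic cube of side $2^{-(b+2)\tau}$ that contains $x$. This side is at most $\delta^3h_j$, so $\pi_j$ is admissible. The order of Theorem~\ref{thm:det} is the slab order given by these maps and the vectors $v_j$ above. Put $\Lambda=\tau^{3d}$.

\begin{lemma}\label{lem:count}
A level-$j$ pancake $Y$ meets $O(\Lambda)$ level-$j$ cells.
\end{lemma}

\begin{proof}
Call a block $b$ \emph{old} if $b\le j/\tau-3$. The grid of an old block has side at least $2^\tau h_j\ge\diam Y$. So $Y$ meets at most $2^d$ cubes of the finest old grid, and on each of these cubes all labels from old blocks are constant.

At most three other blocks contain levels up to $j$. Fix one of them, and let $\pi$ be the map shared by its levels. By Observation~\ref{obs:pancake}, the labels of $x\in Y$ at those levels are determined by the face containing $\pi(x)$ in an arrangement of $O(\tau)$ hyperplanes. Such an arrangement has $O(\tau^d)$ faces. Multiplying the counts proves the lemma.
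\end{proof}

Let $j_0$ be the largest $j\ge0$ with $h_j\ge W$, or $0$ if there is none. Let $j_1$ be the first level with $Mh_{j_1}\le W/n$. Then $0\le j_1-j_0=O(\log(nM))$.

Let $N_j$ be the number of level-$j$ cells that meet $S$. A cube of side $h_j$ is a union of $O(1)$ pancakes, so
\begin{equation}\label{eq:N}
N_{j_0}=O(\Lambda)\qquad\text{and}\qquad N_j=O(\Lambda W/h_j)\quad\text{for all }j\ge j_0 .
\end{equation}

\subsection{Reduction to a Single Cell}

From now on we consider only cells that meet $S$. For a level-$j$ cell $C$, let $a(C)$ and $b(C)$ be points of $S\cap C$ that minimize and maximize $\ip{\cdot,v_j}$, respectively. Let $P_j$ be the length of the path that takes the level-$j$ cells in order and visits $a(C)$ and then $b(C)$ in each.

If $C_1\prec\dots\prec C_m$ are the level-$(j+1)$ cells in $C$, the \emph{chain} of $C$ is the path
\[
a(C),\ a(C_1),\ b(C_1),\ \dots,\ a(C_m),\ b(C_m),\ b(C).
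\]
It has $O(1)$ steps, by Observation~\ref{obs:pancake}. Let $\err(C)$ be its length minus $|a(C)-b(C)|$.

\begin{claim}\label{clm:telescope}
$\cost_\prec(S)\le O(\Lambda W)+\sum_C\err(C)$, where $C$ ranges over the cells of levels $j_0,\dots,j_1-1$.
\end{claim}

\begin{proof}
By~\eqref{eq:N}, $P_{j_0}=O(\Lambda W)$. Replace each segment $a(C)b(C)$ of the level-$j$ path by its chain, and then skip the two endpoints of each chain. The result is the level-$(j+1)$ path, so $P_{j+1}-P_j$ is at most the sum of $\err(C)$ over the level-$j$ cells. Finally, level-$j_1$ cells are intervals of the order and have diameter $O(W/n)$. Hence $\cost_\prec(S)\le P_{j_1}+O(W)$.
\end{proof}

For a level-$j$ cell $C$, let $D=\diam(S\cap C)$. We always have $\err(C)=O(D)$. Call $C$ \emph{tiny} if $D\le\delta h_j$. By~\eqref{eq:N}, the tiny cells of one level have total error $O(\Lambda\delta W)$.

Assign every other cell $C$ to a dyadic cube $Q$ that meets $S\cap C$ and has side $r=2^{-k}\in[D,2D)$. Then
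\begin{equation}\label{eq:window}
S\cap C\subset3Q,\qquad\delta h_j<r\le16dMh_j,\qquad|j-k|\le\tau .
\end{equation}
In the next two claims, fix $Q$ and $j$, and write $\beta=\beta(Q)$ and $\alpha=|\ip{e(Q),v_j}|$.

\begin{claim}\label{clm:err}
A level-$j$ cell $C$ assigned to $Q$ has $\err(C)=O\big(r(M^2\beta^2+\psi(\alpha))\big)$.
\end{claim}

\begin{proof}
If $\alpha<4\delta$, then $\psi(\alpha)=\Omega(1)$ and the bound $\err(C)=O(r)$ suffices. So assume that $\alpha\ge4\delta$, and orient $e=e(Q)$ so that $\ip{e,v_j}=\alpha$.

Consider a step $p\to q$ of the chain. We claim that $\ip{q-p,u}\ge-O(\delta^3h_j)$ for some $u$ with $|u-v_j|\le2\delta$. For the first and last steps, take $u=v_j$. For a step $a(C_s)\to b(C_s)$, take $u=v_{j+1}$. For a step $b(C_s)\to a(C_{s+1})$, take $u=u_{j+1,i}$, where $i$ is the first coordinate in which the two labels differ; the error term accounts for $\pi_{j+1}$. Since $\delta h_j<r$, we obtain
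\[
\ip{q-p,v_j}\ge-2\delta|q-p|-O(\delta^2r).
\]
Write $q-p=te+z$ as in~\eqref{eq:flat}. If $t<0$, this inequality gives $|t|(\alpha-2\delta)=O((\beta+\delta^2)r)$. So for either sign of $t$,
\[
|q-p|\le|t|+2\beta r\le t+O\big((\beta+\delta^2)r/\alpha\big).
\]
The values of $t$ along the chain add up to $\ip{b(C)-a(C),e}\le|a(C)-b(C)|$. Therefore $\err(C)=O((\beta+\delta^2)r/\alpha)$. To finish, note that $\beta/\alpha\le M^2\beta^2+\delta^2/\alpha^2$ and $\delta^2/\alpha\le\delta^2/\alpha^2=O(\psi(\alpha))$.
\end{proof}

\begin{claim}\label{clm:cube}
The level-$j$ cells assigned to $Q$ have total error $O\big(\Lambda r(M^2\beta^2+\psi(\alpha))\big)$.
\end{claim}

\begin{proof}
Suppose that some such cell exists. It contains $x,y\in S\cap 3Q$ with $|x-y|>r/2$ and $|\ip{x-y,v_j}|\le2h_j$. If $\beta\le1/8$, then~\eqref{eq:flat} yields $\alpha r/4\le2h_j+2\beta r$. If $\beta>1/8$, then $\alpha\le8\beta$. In both cases $\alpha r=O(h_j+\beta r)$.

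By~\eqref{eq:flat} and~\eqref{eq:window}, the extent of $S\cap Q$ along $v_j$ is $O((\alpha+\beta)r)=O((1+M\beta)h_j)$, and its diameter is $O(Mh_j)$. Observation~\ref{obs:pancake} and Lemma~\ref{lem:count} now show that $O(\Lambda(1+M\beta))$ level-$j$ cells are assigned to $Q$.

If $\beta\le\delta$, this number is $O(\Lambda)$, and we apply Claim~\ref{clm:err}. If $\beta>\delta$, it is $O(\Lambda M^2\beta^2)$, and we use $\err(C)=O(r)$.
\end{proof}

We are ready to prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Choose $M=\Theta((\log n)^{1/3})$, so that $\tau=O(\log\log n)$ and $j_1-j_0=O(\log n)$. We bound the sum in Claim~\ref{clm:telescope}. The tiny cells contribute $O(\Lambda\delta W\log n)$.

The other cells are assigned to cubes in $\mathcal Q_k$, where $k$ ranges over an interval $K$ with $|K|=O(\log n)$ and $2^{-k}\le2\diam\Gamma$. By~\eqref{eq:window}, a cube $Q\in\mathcal Q_k$ receives cells from $O(\tau)$ levels $j$, each with $|v_j-v_k|\le\tau\delta$. For these levels,~\eqref{eq:psi} gives $\psi(\ip{e(Q),v_j})=O(\tau^2)\cdot\psi(\ip{e(Q),v_k})$. By Claim~\ref{clm:cube}, their total contribution is
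\[
O(\Lambda\tau M^2)\sum_Q\beta(Q)^2r(Q)\ +\ O(\Lambda\tau^3)\sum_{k\in K}\sum_{Q\in\mathcal Q_k}r(Q)\,\psi(\ip{e(Q),v_k}).
\]
Lemmas~\ref{lem:jones} and~\ref{lem:bad} bound the two sums, and we conclude that
\[
\cost_\prec(S)=O\Big(\tau^{3d+5}\Big(M^2+\frac{\log n}{M}\Big)\Big)\cdot W=O\big((\log n)^{2/3}(\log\log n)^{3d+5}\big)\cdot\tsp(S).\qedhere
\]
\end{proof}

\end{document}
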